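\documentclass[a4paper,abstract=true]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ree}{Ree}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\Sz}{Sz}
\DeclareMathOperator{\Tr}{Tr}
\swapnumbers
\newtheorem*{main}{Main Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\let\setminus\smallsetminus
\let\epsilon\varepsilon

\title{Moufang sets on curves and Katz's conjectures\\ on Suzuki and Ree groups}
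\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Katz conjectured that certain explicit families of exponential sums in
characteristics $2$ and $3$ have the simple Suzuki and Ree groups as their
monodromy groups. We prove this. The group in question is generated by two
translation groups of a curve; it induces a Moufang set on one orbit and is
semi-regular elsewhere. The resulting local system is determined by its
behavior at one translation center, and there we match it with the
exponential sums.

\medskip\noindent
\textbf{Mathematics Subject Classification:} 11T23, 14H37, 20C33, 20E42
\end{abstract}

\noindent
In~\cite{Katz19} Katz wrote down local systems on the affine line, given by
one-parameter families of exponential sums, and conjectured that their
monodromy groups are the Suzuki groups and the Ree groups. To describe them,
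let $p\in\{2,3\}$ and $n\ge1$, and put
\[
 q_0=p^n,\qquad r=pq_0,\qquad q=rq_0,\qquad t=q-r+1 .
\]
Let $L$ be a finite field of characteristic~$p$, and let $a\in L$. For $p=2$
let $\psi$ be the character of the Witt ring $W_2(\FF_2)=\mathbb Z/4$ with
$\psi(1)=i$, and put $D=q_0(q-1)$ and
\[
 \Phi(y)=\Bigl[\,y,\ \sum_{j=1}^n y^{1+2^j}\Bigr],\qquad
 T(a,L)=-\sum_{\xi\in L}\psi\bigl(\Tr(\Phi(\xi^t)+[0,a\xi])\bigr).
\]
For $p=3$ let $\psi$ be a non-trivial additive character of $\FF_3$, let
$\chi$ be the quadratic character of~$L^\times$, and put $D=q^2-q+1$ and
\[
 f(y)=y^{q+r+1}-y^{r+2}-y^{2q_0+1}-y,\qquad
 T(a,L)=-\sum_{\xi\in L^\times}\chi(\xi)\,\psi\bigl(\Tr(f(\xi^t)+a\xi)\bigr).
\]
In both cases the numbers $T(a,L)$ are the Frobenius traces of a lisse
$\overline{\mathbb Q}_\ell$-sheaf $\cF$ of rank~$D$ on the affine line
over~$\FF_p$, where $\ell\ne p$.

\begin{main}
The sheaf $\cF$ is geometrically irreducible, and its geometric monodromy
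group~$S$ is as follows.
\begin{enumerate}
\item If $p=2$ then $S$ is the Suzuki group $\Sz(q)$.
\item If $p=3$ then $S$ is the Ree group $\Ree(q)$.
\end{enumerate}
Moreover, the arithmetic monodromy group of $\cF\otimes\alpha^{-\deg}$
over~$\FF_p$ is $\Aut(S)$. Here
$\alpha=-\bigl(\frac{2}{2n+1}\bigr)\bigl(1-(-1)^ni\bigr)$ for $p=2$, with the
Jacobi symbol, and $\alpha=\psi(1)-\psi(-1)$ for $p=3$.
\end{main}

The closest earlier result is due to Alp\"oge, Katz, Navarro, O'Brien and
Tiep~\cite{AKNOT}. For $p=2$ they show that the geometric monodromy group is
either $\Sz(q)$ or $\mathrm{SL}_D$, and they settle the case $q=8$. To our
knowledge, even the finiteness of the monodromy was open for every other simple
Suzuki group and for every simple Ree group. The non-simple group $\Ree(3)$ is
not considered here.

The conjectures go back to work of Gross~\cite{Gross}, who obtained rigid local
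systems from Deligne--Lusztig curves. Katz's formulas are meant to describe the
Kummer pull-backs of these systems, and we prove that $\cF$ is such a
pull-back. We give the polynomial $f$ as it comes out of this identification,
and have not compared its normalization with the one in~\cite{Katz19}.

Our terminology is taken from Grundh\"ofer, Stroppel and Van
Maldeghem~\cite{GSVM}. They study the group generated by two translation groups
of a unital through the Moufang set on the block joining the centers, and show
that the group is semi-regular outside that block. Their list of possible
groups includes the Suzuki and Ree groups. A similar configuration occurs on a
curve, namely the one studied by Skabelund~\cite{Skabelund}. Semi-regularity
produces a local system on the affine line, and the Moufang set yields the
conductors which make this system rigid. Section~\ref{sec:curves} thus
rederives facts that are essentially contained in~\cite{Gross}
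and~\cite{Katz19}, and it reduces the problem to the action of one translation
group at its center. The new step is the comparison at that center, in
Sections~\ref{sec:suzuki} and~\ref{sec:ree}. It is a stationary phase
computation; compare~\cite{AS}, and see~\cite{IT} for the method of detecting
Galois representations on affinoids with good reduction.

\section{Curves, translations and Moufang sets}\label{sec:curves}

Let $k$ be an algebraic closure of~$\FF_q$. By a \emph{translation group} of a
curve, with center~$P$, we mean a $p$-group of automorphisms that fixes $P$ and
is semi-regular on all other points. A transitive permutation group gives a
\emph{Moufang set} if the stabilizer of a point has a normal subgroup that is
regular on the remaining points. The conjugates of this subgroup are the
\emph{root groups}.

Put $N=q^p$, $u=x^q-x$ and $w=u^{q-1}$. Let $Y$ be the smooth projective curve
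defined by
\[
 v_j^q-v_j=x^{jq_0}u\qquad(1\le j\le p-1),
\]
and let $P$ be the unique pole of~$x$. The maps
\[
 x\mapsto x+b_0,\qquad v_1\mapsto v_1+b_0^{q_0}x+b_1,\qquad
 v_2\mapsto v_2+2b_0^{q_0}v_1+b_0^{2q_0}x+b_2
\]
with $b_j\in\FF_q$ form a group $Q$ of order~$N$ (omit $v_2$ if $p=2$). The
quotient $Y/Q$ is the $u$-line, and the covering is \'etale for $u\ne\infty$.
So $Q$ is a translation group with center~$P$. Let $M\le Q$ be the abelian
subgroup given by $b_0=0$. The center $Z$ of $Q$ consists of the maps where
only $b_{p-1}$ may be non-zero.

The following facts are well known; see \cite{HS}, \cite{Pedersen} and
\cite[Chapter~12]{HKT}.

\begin{theo}\label{known}
The genus $g$ of\/ $Y$ is $q_0(q-1)$ if $p=2$, and
$\frac32q_0(q-1)(q+q_0+1)$ if $p=3$. The group $S=\Aut(Y)$ is $\Sz(q)$ or
$\Ree(q)$, respectively, and its elements are defined over~$\FF_q$. The set\/
$\Omega=Y(\FF_q)$ is an orbit of size $N+1$, and the conjugates of\/ $Q$ are
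the root groups of a Moufang set on~$\Omega$. Any two of them generate~$S$. The
stabilizer of~$P$ is $B=Q\rtimes C$, where $C\cong\FF_q^\times$ acts on $x$ by
multiplication and is transitive on $Z\setminus\{1\}$.
\end{theo}

In particular, $Y/B$ is the $w$-line. The number $t$ is odd and divides $N+1$,
so it is prime to $|B|=N(q-1)$. The formulas for the genus give
\begin{equation}\label{genus}
 2g-1+N=(q-1)(N+1)/t .
\end{equation}

\begin{lemm}\label{invariant}
The group $S$ has exactly one short orbit outside~$\Omega$, with stabilizers of
order~$t$. The curve $Y/S$ has a coordinate $s=A(w)^t/w^N$ vanishing on that
orbit, where $A\in\FF_p[w]$ is monic of degree $(N+1)/t$.
\end{lemm}

\begin{proof}
Every element of order $p$ lies in a root group. So the stabilizers of points
outside $\Omega$ have orders $m_j$ prime to~$p$. By the Hurwitz formula for~$Q$,
the different exponent of $Y\to Y/Q$ at~$P$ is $2g-2+2N$. Hence that of
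$Y\to Y/B$ is $2g-2+Nq$. The Hurwitz formula for $S$ now reads
\[
 2g-2=-2|S|+(N+1)(2g-2+Nq)+|S|\sum_j(1-1/m_j),
\]
where the sum runs over the short orbits outside~$\Omega$. Using
$|S|=(N+1)N(q-1)$ and~\eqref{genus}, we find that this sum is $1-1/t$. Each
term is at least $1/2$, so there is just one term.

Let $s$ be a coordinate on $Y/S$ with its pole under $\Omega$ and its zero
under the second short orbit. As a function of~$w$, it has a simple pole at
$\infty$ and a pole of order $N$ at~$0$; these points correspond to the two
orbits of $B$ on~$\Omega$. All zeros have order~$t$, because $B$ is
semi-regular on the second orbit. We scale $s$ so that $A$ is monic. Then $s$
is unique, and therefore defined over~$\FF_p$.
\end{proof}

Let $X$ be the curve obtained from $Y$ by adjoining an element $a$ with
\begin{equation}\label{adef}
 a^t=-s=-\epsilon u^{q-1},\qquad\text{where }\ \epsilon=s/w\in1+w^{-1}\FF_p[w^{-1}].
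\end{equation}
We extend the action of $S$ to $X$ by letting it fix~$a$.

\begin{prop}\label{semiregular}
The covering $X\to Y$ is totally ramified over~$\Omega$, so we may regard\/
$\Omega$ as a subset of~$X$. The group $S$ is semi-regular on
$X^\circ=X\setminus\Omega$. The quotient $X^\circ/S$ is the affine line with
coordinate~$a$, and $X^\circ/B\cong\Gm$.
\end{prop}

\begin{proof}
The poles of $s$ on $Y$ have order~$|B|$, which is prime to~$t$. This gives the
first assertion. The zeros of $s$ on $Y$ have order~$t$, so $a$ has simple
zeros on~$X$. Thus $a\colon X^\circ\to\Af^1$ is \'etale over~$0$, and by
Lemma~\ref{invariant} it is \'etale elsewhere. Finally, $X/B$ arises from the
$w$-line by adjoining a $t$-th root of~$w^{-N}$. So it is rational, and
$\Omega/B$ consists of two points.
\end{proof}

Each representation $\rho$ of $S$ therefore defines a lisse sheaf $\cV_\rho$ on
$\Af^1$ over~$\FF_q$, with geometric and arithmetic monodromy group~$\rho(S)$.
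The inertia group at $\infty$ acts through~$B$, and its wild part acts
through~$Q$. The Swan conductor at $\infty$ is an additive function of the
restriction to~$Q$, and we regard it as a function $\Sw$ on the virtual
characters of~$Q$.

\begin{coro}\label{swanreg}
The regular character $\mathrm{reg}$ of\/ $Q$ satisfies
$\Sw(\mathrm{reg})=N+1$.
\end{coro}

\begin{proof}
Since $Q$ is a root group, the permutation character of $S$ on $\Omega$
restricts to $1+\mathrm{reg}$. The corresponding sheaf is the direct image of
the constant sheaf on $X^\circ/B\cong\Gm$, so its Euler characteristic is~$0$.
By the Grothendieck--Ogg--Shafarevich formula, this Euler characteristic equals
$N+1-\Sw(\mathrm{reg})$.
\end{proof}

We quote some character values from Suzuki~\cite{Suzuki} and Ward~\cite{Ward}.
For $p=2$, the group $S$ has two complex conjugate irreducible characters of
degree~$D$. They take the value $-q_0$ on $Z\setminus\{1\}$, the values
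$\pm iq_0$ on $Q\setminus Z$, and the value $0$ on $B\setminus Q$. For $p=3$
there is one irreducible character of degree~$D$. It is rational, with value
$1-q$ on $Z\setminus\{1\}$ and value $1$ on $Q\setminus Z$. From now on, $\rho$
denotes one of these characters.

\begin{lemm}\label{characters}
Let $\theta$ be a linear character of\/ $M$ that is non-trivial on~$Z$.
\begin{enumerate}
\item If $p=2$ then $\rho|_B$ is irreducible, and\/
  $\Ind_M^B\theta=q_0(\rho+\bar\rho)|_B$.
\item If $p=3$ then $\rho|_B=\nu+\tau$, where $\nu$ is the character of order
  $2$ of\/ $B/Q$, and $\tau=\Ind_M^B\theta$ is irreducible of degree $D-1$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $p=2$, so that $M=Z$. The norm of $\rho|_B$ is
$(D^2+(N-1)q_0^2)/|B|=1$, and $\rho|_B\ne\bar\rho|_B$. Both characters contain
$\theta$ with multiplicity $(D+q_0)/q=q_0$. As $|B:M|=2q_0D$, they account for
all of $\Ind_M^B\theta$.

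Let $p=3$. The trivial character occurs once in~$\rho|_Q$. So $\rho|_B$
contains a unique linear character $\nu$ of~$B/Q$, and $\nu$ is real. It is
non-trivial, because the permutation character on $\Omega$ has constituents of
degrees $1$ and $N$ only. The character $\tau=\rho|_B-\nu$ takes the values
$q^2-q$, $-q$, $0$ on $\{1\}$, $Z\setminus\{1\}$, $Q\setminus Z$, respectively.
Thus $\tau|_Q$ has norm $q-1$, and it involves each of the $q-1$ non-trivial
characters of~$Z$. These are permuted transitively by~$C$, so $\tau$ is
irreducible. Finally, $\tau|_M$ contains $\theta$ with multiplicity~$1$, and
$|B:M|=q^2-q$.
\end{proof}

The next result uses Katz's Euler characteristic criterion for
rigidity~\cite[1.1.2]{Katz96}.

\begin{prop}\label{rigid}
Let $\cF'$ be a lisse sheaf on $\Af^1_k$. If the representations of the inertia
group at $\infty$ on $\cF'$ and on $\cV_\rho$ are isomorphic, then
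$\cF'\cong\cV_\rho$.
\end{prop}

\begin{proof}
Put $\cE=\cV_\rho^\vee\otimes\cF'$, and let $j\colon\Af^1\to\mathbb P^1$ be the
inclusion. The Euler characteristic of $j_*\cE$ is
\begin{equation}\label{euler}
 D^2-\Sw(\bar\rho\rho)+\dim\End_B(\rho).
\end{equation}
We claim that this number is~$2$.

For $p=2$ we have $\bar\rho\rho=q_0^2+\frac{q-2}{2}\,\mathrm{reg}$ on~$Q$. So
Corollary~\ref{swanreg} gives $\Sw(\bar\rho\rho)=(q-2)(q^2+1)/2=D^2-1$, and the
last term of~\eqref{euler} is~$1$.

For $p=3$, the character $\rho$ occurs in $\Ind_B^S\nu$. So $\cV_\rho$ is a
summand of the direct image of a non-trivial Kummer sheaf on
$X^\circ/B\cong\Gm$. Such a sheaf has no cohomology, whence
$\Sw(\tau)=\Sw(\rho)=D$. On $Q$ we have
$\bar\rho\rho=1+(q-1)\,\mathrm{reg}-(q-2)\tau$. Therefore
$\Sw(\bar\rho\rho)=(q-1)(q^3+1)-(q-2)D=D^2$, and the last term
of~\eqref{euler} is~$2$.

It follows that $H^0(\mathbb P^1,j_*\cE)$ or $H^2(\mathbb P^1,j_*\cE)$ is
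non-zero. By duality, there is a non-zero homomorphism between $\cV_\rho$ and
$\cF'$, in one direction or the other. It is an isomorphism, since $\cV_\rho$
is irreducible and the ranks agree.
\end{proof}

\section{Local monodromy at a translation center}\label{sec:local}

We write $\cL_\psi(h)$ and $\cL_\chi(h)$ for the Artin--Schreier--Witt and
Kummer sheaves. For $p=2$, a function $h$ is identified with the Witt vector
$[0,h]$. The sign $\equiv$ denotes congruence modulo the image of Frobenius
minus the identity. Congruent arguments give isomorphic sheaves~$\cL_\psi$.

The stalk of $\cF$ at $a$ is
\[
 H^1_c\bigl(\Af^1,\cL_\psi(\Phi(\xi^t)+[0,a\xi])\bigr)
 \quad\text{or}\quad
 H^1_c\bigl(\Gm,\cL_\chi(\xi)\otimes\cL_\psi(f(\xi^t)+a\xi)\bigr),
\]
respectively. The Swan conductor at $\xi=\infty$ is $(1+q_0)t=D+1$ in the first
case and $(q+r+1)t=D$ in the second. It does not depend on~$a$, so $\cF$ is
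lisse of rank~$D$.

Let $K=\FF_q((1/a))$, and let $\cF_\infty$ be the representation of the
absolute Galois group of $K$ given by~$\cF$. It is the cohomology group above,
taken over an algebraic closure~$\bar K$. For $p=3$ we use Laumon's principle
of stationary phase \cite[2.3.3, 2.4.3, 2.5.3]{Laumon}: as a representation of
the inertia group, $\cF_\infty$ is the direct sum of the tame quadratic
character and a totally wild representation of dimension $D-1$.

Let $E$ be the completion of $\FF_q(X)$ at~$P$. Then $E/K$ is totally ramified
with group~$B$. The field $K_1=E^M$ contains $x$, and its residue field
is~$\FF_q$. The sheaf $\cL_\psi(x^{(p-1)q_0}u)$ defines a character $\theta$ of
the absolute Galois group of~$K_1$. The equation for $v_{p-1}$ shows that
$\theta$ factors through $M$ and is non-trivial on~$Z$.

\begin{prop}\label{criterion}
Assume that the restriction of $\cF_\infty$ to $K_1$ contains $\theta\otimes H$,
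where $H\ne0$ is unramified. Then Frobenius acts on $H$ as a scalar~$c$, and
$\cF\cong\cV_\rho\otimes c^{\deg}$ over~$\FF_q$, for a suitable choice
of~$\rho$.
\end{prop}

\begin{proof}
By Frobenius reciprocity there is a non-zero homomorphism
$\Ind_M^B\theta\to\cF_\infty$ of representations of the inertia group of~$K$.
We apply Lemma~\ref{characters} and compare dimensions. For $p=2$, we see that
$\cF_\infty$ is $\rho|_B$ or $\bar\rho|_B$ on inertia. For $p=3$, its wild part
is~$\tau$, so it is $\nu+\tau=\rho|_B$.

Proposition~\ref{rigid} now shows that $\cF$ and $\cV_\rho$ are geometrically
isomorphic. As they are geometrically irreducible, we have
$\cF\cong\cV_\rho\otimes c^{\deg}$ for some constant~$c$. The Galois group of
$K_1$ acts on $\cV_\rho$ through~$M$, and its inertia group maps onto~$M$. So
the part of $\cF_\infty$ on which that inertia group acts by $\theta$ is a
multiple of $\theta\otimes c^{\deg}$.
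\end{proof}

We shall find $\theta$ by means of the following standard lemma.

\begin{lemm}\label{disc}
Let $R$ be the valuation ring of a finite separable extension of~$K$, and let\/
$\cU$ be an open subscheme of\/ $\Af^1_R$ containing the special fiber. Let
$\cG$ be a lisse sheaf of rank one on~$\cU$ whose restriction $\cG_0$ to the
special fiber is wildly ramified at~$\infty$. Then $H^1_c(\Af^1_k,\cG_0)$
embeds into $H^1_c(\cU_{\bar K},\cG)$. The embedding commutes with the Galois
action, and with all automorphisms of\/ $(\cU,\cG)$ lying over automorphisms
of~$R$.
\end{lemm}

\begin{proof}
Since $\cU$ is smooth over~$R$, the complex of nearby cycles of $\cG$
is~$\cG_0$. By \cite[XIII, 2.1.7]{SGA7} there are natural maps
\[
 H^1_c(\Af^1_k,\cG_0)\to H^1_c(\cU_{\bar K},\cG)\to
 H^1(\cU_{\bar K},\cG)\to H^1(\Af^1_k,\cG_0)
\]
whose composite is the map forgetting supports. The composite is bijective
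because $\cG_0$ is totally wild at~$\infty$.
\end{proof}

The estimates below take place in the Tate algebra in a variable~$\zeta$, with
the Gauss norm. We write $O(m)$ for an element of norm at most~$|x|^m$, and we
call an element \emph{small} if its norm is less than~$1$. A \emph{$1$-unit} is
the sum of $1$ and a small element. It has a unique $t$-th root among the
$1$-units, given by the binomial series. Note that $\epsilon=1+O(q-q^2)$.

\section{Suzuki groups}\label{sec:suzuki}

In this section $p=2$. Witt vectors of length two are added by the rule
$[y,z]+[y',z']=[y+y',z+z'+yy']$. Hence
\begin{equation}\label{quadratic}
 \Phi(y+\eta)=\Phi(y)+\Phi(\eta)+[0,\langle y,\eta\rangle],\qquad
 \langle y,\eta\rangle=y\eta+\sum_{j=1}^n\bigl(y^{2^j}\eta+y\eta^{2^j}\bigr).
\end{equation}
Put $\beta=(x^2+x)^{q_0}=x^r+x^{q_0}$.

\begin{lemm}\label{witt}
Over the polynomial ring $\FF_2[x,\eta]$ we have
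\[
 \langle\beta,\eta\rangle\equiv u\eta,\qquad u\beta\equiv\beta,\qquad
 \Phi(\beta)\equiv\Phi(x^2+x)\equiv[0,x^{q_0}u].
\]
\end{lemm}

\begin{proof}
Write $\gamma=x^2+x$. Then $\beta\eta^{2^j}\equiv\gamma^{2^{n-j}}\eta$, so
$\langle\beta,\eta\rangle\equiv\eta\sum_{j=0}^{2n}\gamma^{2^j}=u\eta$.
Substituting $\eta=\beta$ gives
$u\beta\equiv\langle\beta,\beta\rangle=\beta^2\equiv\beta$.

Next, $\Phi(\beta)\equiv\Phi(\gamma)$ and $\Phi(x^2)\equiv\Phi(x)$, and
$2\Phi(x)=[0,x^2]$. Thus $\Phi(\gamma)\equiv[0,x^2+\langle x^2,x\rangle]$ by
\eqref{quadratic}. Finally,
\[
 x^2+\langle x^2,x\rangle\equiv
 x^2+\sum_{j=1}^{n+1}x^{1+2^j}+\sum_{j=0}^{n-1}x^{1+2^j}
 =x^{1+q_0}+x^{1+r}\equiv x^{q_0}u. \qedhere
\]
\end{proof}

\begin{theo}\label{suzuki}
If $p=2$ then $\cF\cong\cV_\rho\otimes c^{\deg}$ over $\FF_q$, for a suitable
choice of~$\rho$, where $c=-q_0(1-i)$.
\end{theo}

\begin{proof}
We have $r-2+t=q-1$ and $t-1=q_0(r-2)$. Since $\beta^{q_0}=x^q+x^{q/2}$, there
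is a $1$-unit $\lambda_0\in K_1$ with
$\lambda_0^t=\epsilon(u/\beta^{q_0})^{r-2}$. By~\eqref{adef}, the element
$\xi_0=\lambda_0u\beta/a$ satisfies $\xi_0^t=\beta$. We introduce the
coordinate $\zeta$ by $\xi=\xi_0(1+\zeta/\beta)$ and put
\[
 y=\xi^t=\beta+\eta .
\]
Then $\eta$ is a polynomial in $\zeta$ over~$K_1$, and $\eta-\zeta$ is small.

The quotient $\lambda=a\xi/(uy)$ is a $1$-unit, and
$\lambda^t=\epsilon(u/y^{q_0})^{r-2}$. Write $u/y^{q_0}=1+e$, so that
\[
 e=(x^{q/2}+x+\eta^{q_0})/y^{q_0}=O(-q/2).
\]
As $(q_0-1)/t$ is a $2$-adic unit, we obtain
\[
 \lambda=\epsilon^{1/t}(1+e^2)^{(q_0-1)/t}=1+e^2+O(-2q).
\]
Moreover,
\[
 ue^2=\frac{(x^q+x)(x^q+x^2+\eta^r)}{x^{2q}+x^q+\eta^r}=1+O(2-q).
\]
Now $y=O(r)$, $uy=O(q+r)$ and $r+2<q$. Therefore
\[
 a\xi=uy\lambda=uy+y+h
\]
with a small polynomial $h\in K_1[\zeta]$. Together with~\eqref{quadratic} and
Lemma~\ref{witt}, this gives the following congruence over $K_1[\zeta]$:
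\begin{align*}
 \Phi(\xi^t)+[0,a\xi]
 &=\Phi(\beta)+\Phi(\eta)
   +[0,\langle\beta,\eta\rangle+u\eta+u\beta+\beta+\eta+h]\\
 &\equiv[0,x^{q_0}u]+\Phi(\eta)+[0,\eta+h].
\end{align*}

The first summand contributes the character~$\theta$. The remaining summands
define a lisse sheaf on the $\zeta$-line over the valuation ring of~$K_1$. Its
reduction is $\cG_0=\cL_\psi(\Phi(\zeta)+[0,\zeta])$, with Swan conductor
$1+q_0$ at~$\infty$. By Lemma~\ref{disc}, the restriction of $\cF_\infty$ to
$K_1$ contains $\theta\otimes H$, where $H=H^1_c(\Af^1_k,\cG_0)$ has
dimension~$q_0$. So Proposition~\ref{criterion} applies, and
\[
 q_0c=-\sum_{\zeta\in\FF_q}\psi\bigl(\Tr(\Phi(\zeta)+[0,\zeta])\bigr).
\]

An element $\zeta$ of trace $0$ has the form $b^2+b$ with $b\in\FF_q$. It
contributes $1$ to the sum, by Lemma~\ref{witt}. The elements of trace $1$ are
the elements $1+\zeta$ with $\zeta$ of trace~$0$. Here
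$\langle1,\zeta\rangle$ has trace~$0$, and $\Tr\Phi(1)=(2n+1)^2=1$ in
$\mathbb Z/4$. So each of them contributes~$-i$. We obtain
$q_0c=-\frac q2(1-i)$, as claimed.
\end{proof}

\section{Ree groups}\label{sec:ree}

In this section $p=3$, so $q_0\ge3$.

\begin{theo}\label{ree}
If $p=3$ then $\cF\cong\cV_\rho\otimes c^{\deg}$ over $\FF_q$, where $c$ is the
Gauss sum $\sum_{b\in\FF_q^\times}\chi(b)\psi(\Tr b)$.
\end{theo}

\begin{proof}
Put $y_0=x+x^{-q_0}$, and let $\lambda_0\in K_1$ be the $1$-unit with
$\lambda_0^t=\epsilon(u/y_0^q)^{q-1}$. Since $t$ is odd and $t(q+r+1)=D$, the
element $\xi_0=-\lambda_0y_0^{q+r+1}/a$ satisfies $\xi_0^t=y_0$. Over
$K_1(\sqrt x)$ we introduce the coordinate $\zeta$ by
$\xi=\xi_0(1+\zeta x^{-1-r/2})$, and put
\[
 y=\xi^t=x+\eta,\qquad \eta=x^{-q_0}+\eta'.
\]
Then $\eta'=O(-r/2)$ and $\eta=O(-q_0)$, and $x^r\eta'^2-\zeta^2$ is small.

The quotient $\lambda=-a\xi/y^{q+r+1}$ is a $1$-unit, and
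$\lambda^t=\epsilon(u/y^q)^{q-1}$. We have $u/y^q=1-e$ with
$e=(x+\eta^q)/y^q=O(1-q)$. The $3$-adic integer $(q-1)/t$ is congruent to $-1$
modulo~$3$, so $\lambda=1+e+O(2-2q)$.

Let $\approx$ denote equality up to a small term. As $r+3<q$ and
$y^{r+1}\eta^q$ is small, we find
\[
 a\xi=-y^{q+r+1}\lambda\approx-y^{q+r+1}-xy^{r+1}.
\]
Consequently
\[
 f(y)+a\xi\approx-y^{r+1}(y+x)-y^{2q_0+1}-y .
\]
We treat the three terms in turn, using $rq_0>2$ and $q_0^2>q_0+1$:
\begin{align*}
 -y^{r+1}(y+x)&=(x^r+\eta^r)(x^2-\eta^2)\approx x^{r+2}-x^r\eta^2,\\
 -y^{2q_0+1}&=-(x^{q_0}+\eta^{q_0})^2(x+\eta)\approx-x^{2q_0+1}-x^{2q_0}\eta,\\
 -y&\approx-x .
\end{align*}
Substituting $\eta=x^{-q_0}+\eta'$ gives
$-x^r\eta^2-x^{2q_0}\eta=x^{q_0}-x^r\eta'^2$. Altogether,
\[
 f(\xi^t)+a\xi=\bigl(x^{r+2}-x^{2q_0+1}+x^{q_0}-x\bigr)+h,
 \qquad\text{where } h\in K_1[\xi] \text{ and } h\approx-\zeta^2 .
\]
The term in parentheses is congruent to $x^{2q_0}u$, because
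$(x^{r+2})^{q_0}=x^{2q_0+q}$. So it contributes the character~$\theta$.

Let $\kappa$ be the quadratic character attached to $K_1(\sqrt x)/K_1$. The
element $\xi_0^t/x$ is a $1$-unit and $t$ is odd. Thus $\xi_0/x$ is a square
in~$K_1$, and $\cL_\chi(\xi_0)$ gives the character~$\kappa$. Over $K_1$ we
therefore have
\[
 \cF_\infty\cong\theta\otimes\kappa\otimes H^1_c(\Gm,\cG),\qquad
 \cG=\cL_\chi(\xi/\xi_0)\otimes\cL_\psi(h).
\]
Let $R$ be the valuation ring of $K_1(\sqrt x)$, and let $\cU$ be the open
subscheme of the $\zeta$-line over $R$ where $\xi/\xi_0$ is invertible. It
contains the special fiber, and its generic fiber is~$\Gm$. The sheaf $\cG$ is
lisse on~$\cU$, with reduction $\cL_\psi(-\zeta^2)$. Lemma~\ref{disc} embeds
the one-dimensional space $H=H^1_c(\Af^1_k,\cL_\psi(-\zeta^2))$ into
$H^1_c(\Gm,\cG)$.

The non-trivial automorphism of $K_1(\sqrt x)/K_1$ fixes the functions
$\xi/\xi_0$ and~$h$. It sends $\zeta$ to~$-\zeta$, since $r$ is odd. The map
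$\zeta\mapsto-\zeta$ acts as $-1$ on~$H$, because its invariants are the
cohomology of $\cL_\psi(-z)$ on the $z$-line, which vanishes. Hence the Galois
group of $K_1$ acts on the image of $H$ as $\kappa\otimes H$, with $H$
unramified. The two factors $\kappa$ cancel, so $\cF_\infty$ contains
$\theta\otimes H$.

Now Proposition~\ref{criterion} applies. Since $-1$ is not a square in~$\FF_q$,
the Frobenius eigenvalue on $H$ is
$-\sum_{\zeta\in\FF_q}\psi(\Tr(-\zeta^2))=c$.
\end{proof}

\section{Proof of the Main Theorem}

By Theorems~\ref{suzuki} and~\ref{ree}, the sheaf $\cF$ is geometrically
isomorphic to~$\cV_\rho$. The character $\rho$ is irreducible, and it is
faithful because $S$ is simple. So $\cF$ is geometrically irreducible, with
geometric monodromy group~$S$.

Next we check that $\alpha^{2n+1}=c$. For $p=3$ this is the Hasse--Davenport
relation. For $p=2$, distinguishing the residues of $n$ modulo~$4$ gives
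\[
 \bigl(1-(-1)^ni\bigr)^{2n+1}=\Bigl(\frac{2}{2n+1}\Bigr)q_0(1-i),
\]
and the assertion follows. Thus $\cF\otimes\alpha^{-\deg}$ is isomorphic to
$\cV_\rho$ over~$\FF_q$. Its arithmetic monodromy group $\Gamma$ over $\FF_p$
therefore contains $S$ as a normal subgroup of index at most $2n+1$.

The curve $X$ and the function $a$ are defined over~$\FF_p$. The Frobenius
automorphism of the constant field of $\FF_q(X)$ raises the parameters of $Q$
and $C$ to their $p$-th powers. So it induces a field automorphism of $S$ of
order $2n+1$, and this generates the outer automorphism group of~$S$. Hence
conjugation maps $\Gamma$ onto $\Aut(S)$. Since $|\Aut(S)|=(2n+1)|S|$, we
conclude that $\Gamma\cong\Aut(S)$. \qed

\section{Consequences for sums and curves}

If $L$ has degree $m$ over $\FF_q$ then $T(a,L)/c^m$ is a value of~$\rho$. By
the character tables in \cite{Suzuki} and~\cite{Ward}, it lies in
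\[
 \{D,\,-q_0,\,\pm iq_0,\,\pm1,\,0\}\quad\text{for }p=2,\qquad
 \{D,\,1-q,\,3,\,\pm1,\,0\}\quad\text{for }p=3,
\]
however large $L$ is. By Chebotarev's theorem, each value occurs with limiting
frequency equal to the proportion of elements of $S$ on which $\rho$ takes it.

Now let $p=2$ and $a\in k$, and consider the cyclic covering of degree $4$ of
the $\xi$-line defined by the Witt vector $\Phi(\xi^t)+[0,a\xi]$. Its first
cohomology is the sum of the stalk of $\cF$ at~$a$, the complex conjugate of
that stalk, and the first cohomology of the curve $v^2+v=\xi^t$. The latter
curve is a quotient of a hermitian curve, because $t$ divides $q^2+1$. By the
Main Theorem, the Frobenius eigenvalues on the stalk are powers of $\alpha$
times roots of unity. So these coverings form a one-parameter family of
supersingular curves of genus $D+(t-1)/2$.

\end{document}
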